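# Optimal homogeneous boxes and polynomial approximation for hypergraphs of bounded higher-arity VC-dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chernikov and Towsner proved, without bounds, that hypergraphs of bounded $\mathrm{VC}_r$-dimension are approximately built from $r$-ary relations. We prove this with polynomial bounds in every arity, and deduce the optimal tower-type regularity lemma for bounded $\mathrm{VC}_2$-dimension. We then determine what survives when no error is allowed. Every $n$-vertex 3-graph of bounded $\mathrm{VC}_2$-dimension, and more generally every 3-graph omitting a fixed induced subgraph, has a complete or empty tripartite subgraph with parts of size $\Omega(\log n/\log\log n)$. This order is best possible. The previous bound, due to Conlon, Fox and Sudakov, was $(\log n)^{1/2+\delta}$. The method also gives the optimal dependence on the density in Nikiforov's blow-up theorem, for every graph.

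## 1. Introduction

All ground sets are finite and logarithms are natural. Let $V=V_1\times\dots\times V_k$ carry a product probability measure $\mu$, uniform unless stated otherwise. Two sets are *$\varepsilon$-close* if their symmetric difference has measure at most $\varepsilon$. A *box* is a product of subsets of the $V_i$.

A *cylinder intersection* is a set $T_1\cap\dots\cap T_k$ in which membership in $T_i$ does not depend on $x_i$. For $k=3$, this is the set of triangles of a tripartite graph. A *$j$-ary fibre* of $E\subseteq V$ is obtained by fixing all but $j$ coordinates. We also regard it as a subset of $V$ that ignores the fixed coordinates.

For $k=r+1$, we write $\mathrm{VC}_r(E)<d$ if no box $A_1\times\dots\times A_r$ with all $|A_i|=d$ is shattered by the fibres $E_z$, $z\in V_k$. For $k>r+1$, we require this of every $(r+1)$-ary fibre. A $k$-graph is identified with its set of ordered edges.

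Chernikov and Towsner [CT] proved that a relation of bounded $\mathrm{VC}_r$-dimension is $\varepsilon$-close to a Boolean combination of boundedly many fibres of arity at most $r$. We address two questions: how much *exact* structure such a relation has, and how efficient the approximation is.

### Exact structure

A tripartite subgraph of a 3-graph is *homogeneous* if all or none of its crossing triples are edges. Every $n$-vertex 3-graph has one with parts of size $\Omega(\sqrt{\log n})$, and random 3-graphs have nothing of larger order.

For 3-graphs with no induced copy of a fixed $H$, Rödl and Schacht [RS] gained an unbounded factor. Conlon, Fox and Sudakov [CFS] obtained $(\log n)^{1/2+\delta}$ with $\delta=1/(55|V(H)|^2)$, and gave examples with upper bound $O(\log n)$. Our main theorem determines the correct order.

**Theorem 1.**

(a) *For every 3-graph $H$ there is $c_H>0$ such that every sufficiently large $n$-vertex 3-graph with no induced $H$ has a homogeneous tripartite subgraph with parts of size at least*
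$$c_H\frac{\log n}{\log\log n}.$$

(b) *There is an absolute $c>0$ such that, for $n\ge n_0(d)$, every $E\subseteq[n]^3$ with $\mathrm{VC}_2(E)<d$ and $\mu(E)\ge1/\log n$ contains a box with sides at least $c\log n/(d^2\log\log n)$.*

(c) *There are $d_0$ and $H_0$ such that, for all large $n$, some $n$-vertex 3-graph with $\mathrm{VC}_2<d_0$ and no induced $H_0$ has no homogeneous tripartite subgraph with parts of size at least $100\log n/\log\log n$.*

The proof needs large boxes in cylinder intersections of density $(\log n)^{-C}$. Nikiforov [N] proved that a graph with $\gamma n^h$ copies of an $h$-vertex graph $H$ contains a blow-up of $H$ with parts of size $c_H(\gamma)\log n$. Mubayi [M] recently proved the hypergraph analogue.

The graph constant was improved in [RS, FLW, FWZ]. To our knowledge, all previous bounds are polynomial in $\gamma$ when $H$ contains a triangle, which is too weak for Theorem 1. The conjectured order is $1/\log(1/\gamma)$, which random graphs show to be best possible. Girão, Hunter and Wigderson [GHW] proved it for triangle-free $H$. We prove it for all $H$.

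**Theorem 2.** *For every $h$-vertex graph $H$ there is $c>0$ such that the following holds whenever $e^{-c\sqrt{\log n}}\le\gamma\le1/2$. Every $n$-vertex graph with at least $\gamma n^h$ labelled copies of $H$ contains a blow-up of $H$ with parts of size at least $c\log n/\log(1/\gamma)$.*

### Approximate structure

Chernikov and Towsner asked for explicit and optimal bounds in their theorem. For graphs, polynomial bounds are due to Alon, Fischer and Newman and to Lovász and Szegedy; see [FPS].

For $(r,k)=(2,3)$, Terry and Wolf [TW] obtained wowzer-type bounds. Terry [T1] made the number of pair classes polynomial, with a wowzer-type number of vertex classes. Gishboliner, Shapira and Wigderson [GSW1] reduced the number of vertex classes to $\mathrm{twr}(\mathrm{twr}(\mathrm{poly}(1/\varepsilon)))$. For $r=1$ they obtained partitions of optimal, exponential size [GSW2].

**Theorem 3.** *Let $1\le r<k$, let $\mathrm{VC}_r(E)<d$, let $\mu$ be any product probability measure, and let $0<\varepsilon\le1/2$.*

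(a) *If $k=r+1$, then $E$ is $\varepsilon$-close to a union of at most $(4/\varepsilon)^{2d^r}$ cylinder intersections.*

(b) *For every $k$, $E$ is $\varepsilon$-close to a Boolean combination of at most $\varepsilon^{-C(k,d)}$ of its fibres of arity at most $r$.*

(c) *For $r\ge2$ and $d\ge3$, the exponent in (a) cannot be lowered below $(d-1)^r/(r+1)-1$.*

Put $A_1(x)=2^x$, and let $A_{j+1}(x)$ be the $x$-fold iterate of $A_j$ applied to $1$. Thus $A_2=\mathrm{twr}$. Call an increasing $G:\mathbb N\to\mathbb N$ *elementary* if it is bounded by a fixed iterate of $A_1$. An $\ell$-colouring $c$ of a product set is *$\delta$-uniform* if
$$|\mu(T\cap c^{-1}(a))-\mu(T)/\ell|\le\delta$$
for every colour $a$ and cylinder intersection $T$.

**Theorem 4.** *Fix $1\le r<k$, $d$ and an elementary $G$. There is $C$ such that, for $0<\varepsilon\le1/2$, every sufficiently large $n$-vertex $k$-graph with $\mathrm{VC}_r<d$ admits:*

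- *an equipartition $U_1,\dots,U_t$ and integers $\ell_2,\dots,\ell_r$ with $M:=t\ell_2\cdots\ell_r\le A_r(\lceil\varepsilon^{-C}\rceil)$;*
- *a $1/G(M)$-uniform $\ell_j$-colouring of each $U_{i_1}\times\dots\times U_{i_j}$, for $2\le j\le r$ and $i_1<\dots<i_j$.*

*After at most $\varepsilon n^k$ changes, whether a $k$-set is an edge depends only on the classes of its vertices and the colours of its subsets.*

Nearly homogeneous triads are regular. So for $(r,k)=(2,3)$, this replaces the double tower of [GSW1] by $\mathrm{twr}(\mathrm{poly}(1/\varepsilon))$, matching Terry's lower bound ([T2]; see also [GSW1]).

We do not prove an analogue of Theorem 1 for $k\ge4$.

**Credit for methods.** Section 3 uses the decoupling and odd-moment positivity of Kelley and Meka [KM], developed for graphs in [KLM, FHHK]. We need a version whose error is linear in the spreadness parameter. Building blow-ups one vertex at a time is also the strategy of [FWZ]. The test with a rare event in Section 5 comes from the information-theoretic description of hypercontractivity [Na]. Section 7 adapts the iteration of weak regularity used by Conlon and Fox [CF].

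## 2. Polynomial approximation

**Lemma 5.** *Let $k\ge2$, $\mathrm{VC}_{k-1}(E)<d$ and $Q=d^{k-1}$. Let $w,v:V\to[0,1]$, where $w$ vanishes off $E$ and $v$ vanishes on $E$. Then some cylinder intersection $T$ satisfies*
$$\mathbb E[(w-v)1_T]\ge(\mathbb Ew/4)^Q.$$

*Proof.* Let $\Delta\ge0$ be the maximum of the left side over $T$. Choose independently $z\in V_k$ and an array $X=(x_{i,s})$, with $x_{i,s}\in V_i$ for $i<k$ and $s\in[d]$. For $\omega\in[d]^{k-1}$ put $x_\omega=(x_{i,\omega_i})_{i<k}$.

For each $X$, some set $S(X)\subseteq[d]^{k-1}$ is not of the form $\{\omega:(x_\omega,z)\in E\}$ for any $z$. This is automatic if a row of $X$ has a repeated entry, and follows from the dimension bound otherwise. Hence, for each $S$,
$$\mathbb E\Big[1_{S(X)=S}\prod_{\omega\in S}w(x_\omega,z)\prod_{\omega\notin S}v(x_\omega,z)\Big]=0.$$

Replace the factors $v$ by $w$, one at a time. When replacing the factor at $\omega$, fix all variables except the $k$ variables $(x_\omega,z)$. Every other factor takes values in $[0,1]$ and ignores one of these variables. Their product is therefore an average of indicators of cylinder intersections, so the replacement adds at most $\Delta$.

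Summing over $S$ gives $\mathbb E\prod_\omega w(x_\omega,z)\le Q2^Q\Delta\le4^Q\Delta$. Jensen's inequality, applied once in each of the first $k-1$ coordinates, bounds the left side below by $(\mathbb Ew)^Q$. ∎

Given $W\subseteq E$ and $0<\rho\le1$, take $w=\rho1_W$ and $v=1-1_E$. We obtain a cylinder intersection $T$ with
$$\mu(W\cap T)\ge(\rho\mu(W)/4)^Q,\qquad \mu(T\setminus E)\le\rho\,\mu(W\cap T).\tag{1}$$

*Proof of Theorem 3(a).* While the uncovered part $W$ of $E$ has measure above $\varepsilon/2$, add the set $T$ given by (1) with $\rho=\varepsilon/2$. This takes at most $(4/\varepsilon)^{2Q}$ steps. The sets $W\cap T$ are disjoint, so the total measure covered outside $E$ is at most $\varepsilon/2$. ∎

*Proof of Theorem 3(b).* First let $k=r+1$. Given parameter sets $P_i\subseteq V_i$, let $\mathcal B$ be the algebra generated by the fibres obtained by fixing at least one coordinate to parameters. Put $g=\mathbb E(1_E\mid\mathcal B)$ and $\phi=1_E-g$. Start with all $P_i$ empty.

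If $E$ is not $\varepsilon$-close to $\{g\ge1/2\}$, then $\mathbb E[g(1-g)]>\varepsilon/2$. Apply Lemma 5 with $w=1_E(1-g)$ and $v=(1-1_E)g$. It gives $T$ with $\mathbb E[\phi1_T]\ge\delta:=(\varepsilon/8)^Q$. By $k$ applications of Cauchy–Schwarz,
$$\mathbb E_{x,y}\prod_{J\subseteq[k]}\phi(x_{[k]\setminus J},y_J)\ge\delta^{2^k}.$$

Fix $y$ for which the average over $x$ is at least $\delta^{2^k}$, and add each $y_i$ to $P_i$. Every factor with $J\ne\emptyset$ is measurable in the new algebra, since fibres of fibres are fibres. So $\phi$ has inner product at least $\delta^{2^k}$ with a function that is bounded by $1$ and measurable in the new algebra. Thus $\|g\|_2^2$ increases by at least $\delta^{2^{k+1}}$. The process stops after $m\le\delta^{-2^{k+1}}$ steps, using at most $(m+1)^k$ fibres.

For general $k$, each fibre of arity $j>r$ has $\mathrm{VC}_{j-1}<d$, because fixing coordinates of a shattered box leaves a shattered box. Given a Boolean combination of $N$ fibres, replace each one of arity above $r$ by an $\varepsilon/(kN)$-approximation using fibres of smaller arity. Starting from $E$, at most $k$ rounds suffice, and the bounds remain polynomial. ∎

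*Proof of Theorem 3(c).* Put $k=r+1$, $s=d-1$ and $\theta=k/s^r$. A random subset of $[n]^k$ of density $n^{-\theta}$ contains at most $(s!)^{-k}$ boxes of side $s$ in expectation. So for large $n$ there is a set $\Gamma$ of size $\lceil n^{k-\theta}/2\rceil$ containing none.

Every subset of $\Gamma$ has $\mathrm{VC}_r<d$. Indeed, a shattered box of side $d$ has a sub-box of side $s$ lying in $2^{d^r-s^r}\ge s$ different fibres.

Let $\varepsilon=|\Gamma|/(4n^k)$. By Hoeffding's inequality, any given set is $\varepsilon$-close to at most an $e^{-|\Gamma|/8}$ fraction of the subsets of $\Gamma$. There are at most $2^{kn^rN}$ unions of $N$ cylinder intersections. So some subset needs $N\ge|\Gamma|/(8kn^r)=\Omega(\varepsilon^{1-1/\theta})$. ∎

## 3. A concentration lemma

**Lemma 6.** *For each $m$ there is $C_m$ such that the following holds for $L\ge1$ and $0<\lambda\le1/(C_mL)$. Let $X_1,\dots,X_m,\Omega$ be finite probability spaces, with all measures denoted by $\mu$. Suppose $w_i:X_i\times\Omega\to[0,e^L]$ satisfy*
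$$\mathbb E_zw_i(x,z)\ge1-\lambda,\qquad \mathbb E[w_i1_{A\times B}]\le e^\lambda\big(\mu(A)\mu(B)\big)^{1-\lambda}$$
*for all $x,A,B$. Then $Y(x_1,\dots,x_m)=\mathbb E_z\prod_iw_i(x_i,z)$ satisfies*
$$\|Y-1\|_p\le C_m\lambda L\qquad(1\le p\le L),$$
*where the norm is taken in the product measure.*

*Proof. Upper tail.* For $0\le g\le K$, Hölder's inequality gives
$$\int_0^K\mu(g>s)^{1-\lambda}\,ds\le K^\lambda(\mathbb Eg)^{1-\lambda}.\tag{2}$$
Let $Y_j=\mathbb E_z\prod_{i\le j}w_i$, with $Y_0=1$. Fix $x_1,\dots,x_{j-1}$ and decompose $g=\prod_{i<j}w_i(x_i,\cdot)$ into level sets. For $A\subseteq X_j$, the hypothesis and (2) give
$$\mathbb E_{x_j}[1_AY_j]\le e^{\lambda(1+mL)}\mu(A)^{1-\lambda}\max(1,Y_{j-1}).$$
So the set of $x_j$ with $Y_j>e^{\lambda(1+mL+\tau)}\max(1,Y_{j-1})$ has measure at most $e^{-\tau}$. Consequently
$$\Pr[\log Y>m\lambda(1+mL+\tau)]\le me^{-\tau}\qquad(\tau\ge0).$$

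Put $\xi=\max(0,\log Y)$. Since $\lambda L$ is small, this tail bound gives $\|\xi\|_{2L}=O_m(\lambda L)$ and $\|e^\xi\|_{2L}=O_m(1)$. As $(Y-1)_+\le\xi e^\xi$,
$$\|(Y-1)_+\|_L=O_m(\lambda L).\tag{3}$$

*Both tails.* We induct on $m$. For $m=1$, use (3) and $Y\ge1-\lambda$.

For $m\ge2$, choose an even integer $p\in[L,L+2]$. The hypotheses on the $w_i$ persist with $4L$ in place of $L$, so (3) and the induction hypothesis are available for exponents up to $p+1$. Put $P=Y_{m-1}$ and $R=\mathbb E_zw_m$. Consider the independent random vectors
$$\phi=\prod_{i<m}w_i(x_i,\cdot)-P,\qquad \psi=w_m(x_m,\cdot)-R$$
in $L^2(\Omega)$. Then $Y=PR+\langle\phi,\psi\rangle$. By induction and independence, $\|PR-1\|_p=O_m(\lambda L)$.

Let primes denote independent copies. We have $\langle\phi,\phi'\rangle=\widetilde Y-PP'$, where $\widetilde Y$ is an average of the same kind as $Y$, with $2m-2$ factors. By (3) for $\widetilde Y$ and induction for $P$,
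$$\|\langle\phi,\phi'\rangle_+\|_{p+1}=O_m(\lambda L).$$
Moreover $\mathbb E\langle\phi,\phi'\rangle^{p+1}=\|\mathbb E\phi^{\otimes(p+1)}\|^2\ge0$. Since $p+1$ is odd, the negative part has $(p+1)$-norm no larger than the positive part. Hence $\|\langle\phi,\phi'\rangle\|_p=O_m(\lambda L)$, and the same argument applies to $\psi$. Finally,
$$\mathbb E\langle\phi,\psi\rangle^p=\langle\mathbb E\phi^{\otimes p},\mathbb E\psi^{\otimes p}\rangle\le\big(\mathbb E\langle\phi,\phi'\rangle^p\;\mathbb E\langle\psi,\psi'\rangle^p\big)^{1/2}.$$
As $p$ is even, $\|\langle\phi,\psi\rangle\|_p=O_m(\lambda L)$. ∎

## 4. Optimal blow-ups: proof of Theorem 2

Assume $h\ge2$. Implied constants in this section depend only on $h$. Put $L=4\log(1/\gamma)$ and $\lambda=2L/\log n$. If $c$ is small enough, the assumption on $\gamma$ makes $\lambda L$ as small as we need and gives $e^{hL}\le\lambda\sqrt n$.

Let $T\subseteq[n]^h$ be the set of labelled copies of $H$. For vertex sets $U=(U_1,\dots,U_h)$, define
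$$\rho(U)=\max_{\emptyset\ne B_i\subseteq U_i}\frac{|T\cap\prod_iB_i|}{\prod_i|B_i|}\prod_i\Big(\frac{|B_i|}{n}\Big)^\lambda,$$
with $\rho(U)=0$ if some $U_i$ is empty.

To *select* $z\in U_j$ means to delete $z$ from $U_j$ and, for each $i\neq j$, to keep only those $x\in U_i$ for which some member of $T$ has $x$ in position $i$ and $z$ in position $j$. Call the resulting sets $U^z$.

**Claim.** *If $\rho(U)\ge e^{-L}$, then for every $j$ some $z\in U_j$ has $\rho(U^z)\ge e^{-O(\lambda L)}\rho(U)$.*

Take sets $B_i$ attaining $\rho(U)$. Then $|B_i|\ge ne^{-L/\lambda}=\sqrt n$. Let $\mu_i$ be uniform on $B_i$, and let $\pi$ be uniform on $T\cap\prod B_i$, with marginals $\pi_i$ and $\pi_{ij}$. We have $\pi\le e^L\prod\mu_i$. Maximality gives
$$\pi\Big(\prod_iB_i'\Big)\le\prod_i\mu_i(B_i')^{1-\lambda}\qquad(B_i'\subseteq B_i).$$
Applying this with a single vertex deleted shows that $\pi_i\ge(1-\lambda)\mu_i$.

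Thus the functions $w_i=\pi_{ij}/(\mu_i\mu_j)$, for $i\ne j$, satisfy Lemma 6. For the resulting $Y$,
$$\mathbb E_\pi|Y-1|\le e\|Y-1\|_L=O(\lambda L).$$
Put $a(z)=\mathbb E_{x\sim\pi}\prod_{i\ne j}w_i(x_i,z)$ and $b(z)=\pi_j(z)/\mu_j(z)\ge1-\lambda$. Each $w_i(\cdot,z)$ has $\mu_i$-mean $b(z)$. Therefore, for $z\sim\mu_j$,
$$\mathbb E_za(z)=\mathbb E_\pi Y=1+O(\lambda L),\qquad \mathbb E_zb(z)^{h-1}=\mathbb E_{\prod\mu_i}Y=1+O(\lambda L).$$

Choose $z$ with $a(z)\ge(1-O(\lambda L))b(z)^{h-1}$. The tuples with $x_j=z$ contribute at most $e^{hL}/\sqrt n\le\lambda$ to $a(z)$. For sets $B_i'\subseteq B_i\cap U_i^z$, the definition of $\rho$ gives
$$\pi\Big(\prod_iB_i'\Big)\le\frac{\rho(U^z)}{\rho(U)}\prod_i\mu_i(B_i')^{1-\lambda}.$$
Apply this to $B_j\setminus\{z\}$ and the level sets of the $w_i(\cdot,z)$, and integrate using (2):
$$a(z)-\lambda\le\frac{\rho(U^z)}{\rho(U)}\big(e^{\lambda L}b(z)^{1-\lambda}\big)^{h-1}.$$
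This proves the claim.

Start with all $U_i=[n]$, so that $\rho(U)\ge\gamma\ge e^{-L/2}$. The claim permits $\Omega(1/\lambda)$ selections, cycling through the $h$ positions. The selected vertices are distinct, and those in positions $i,j$ are adjacent whenever $ij\in E(H)$. They form a blow-up with parts of size $\Omega(\log n/\log(1/\gamma))$. ∎

## 5. Boxes that avoid a sparse set of triples

Theorem 1 requires a version of the triangle case that tolerates errors. The preceding argument passes to small subsets, where the errors could concentrate. We therefore optimize over distributions and charge for errors by a linear term.

**Proposition 7.** *There is an absolute $c>0$ with the following property. Let $|V_1|=|V_2|=|V_3|=n$, and let $T\subseteq V$ be a cylinder intersection with $\mu(T)\ge e^{-L}$, where $L\ge1$. Let $t$ be an integer with $L/c\le t\le c\log n/L$. If $|T\setminus E|\le t^{-4}|T|$, then $E$ contains a box with sides at least $t/2$.*

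We write $D(\cdot\|\cdot)$ for relative entropy, $\mathrm{Ent}$ for entropy and $I$ for mutual information. The subscript $e$ ranges over $12,13,23$, and subscripts on $\pi$ denote marginals.

### States

A *state* $\sigma$ consists of a number $Z>0$ and probability distributions $\pi$ on $V$, $\alpha_{ij}$ on $V_i\times V_j$, and $\nu_i$ on $V_i$. With $\nu=\nu_1\nu_2\nu_3$, we require $D(\pi\|\nu)<\infty$ and
$$Z\pi\nu=\alpha_{12}\alpha_{13}\alpha_{23}\quad\text{everywhere on }V.\tag{4}$$

Thus $\nu_i>0$ on the support of $\pi_i$, and $\alpha_e>0$ on the support of $\pi_e$. It follows from (4) that a triple lies in the support of $\pi$ exactly when its three pairs lie in the supports of the $\pi_e$.

For $0<\lambda\le1/2$, define
$$\Phi(\sigma)=2D(\pi\|\nu)-\log Z+\lambda\sum_i\log(n\max\nu_i).$$
Take logarithms in (4) and average over $\pi$. Gibbs' inequality and Shearer's inequality give
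$$\log Z\le D(\pi\|\nu)+2\,\mathrm{Ent}(\pi)-\sum_e\mathrm{Ent}(\pi_e)\le D(\pi\|\nu).$$
Hence
$$\Phi(\sigma)\ge D(\pi\|\nu)+\lambda\sum_i\log(n\max\nu_i),\tag{5}$$
where all terms on the right are nonnegative. Also $|\log Z|\le\Phi(\sigma)$.

Condition (4) is closed and relative entropy is lower semicontinuous, so the sublevel sets of $\Phi$ are compact. Therefore $\Phi(\sigma)+\mathbb E_\pi F$ attains its minimum for every $F:V\to[0,\infty)$.

**Lemma 8.** *There is an absolute $C_0\ge2$ such that the following holds. Let $M\ge1$ and $\lambda M\le1/C_0$. Suppose $F\ge0$ and $\sigma$ minimizes $\Phi+\mathbb E_\pi F$, with minimum at most $M$. Then for each $u$ in the support of $\pi_3$ there is a state $\sigma^u$, with distribution*
$$\pi^u(x,y,z)=\pi(x,y,z)\,\frac{\pi(u\mid x,y)}{\pi_3(u)},$$
*such that $\sum_u\pi_3(u)\Phi(\sigma^u)\le\Phi(\sigma)+C_0\lambda M$.*

*Proof.* The definition of $\Phi$ is symmetric, so each estimate proved for one coordinate or pair holds for all.

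**Step 1: conditioning a state.** Draw $(x,y,z)\sim\pi$, and then draw a finitely valued $U$ from an arbitrary kernel $g(u\mid x,y)$. Let $p$ be the law of $U$. Let $g_1(u\mid x)$ and $g_2(u\mid y)$ be its conditional laws, set equal to $p(u)$ off the supports of $\pi_1$ and $\pi_2$.

For $p(u)>0$, define $\sigma^u$ as follows:

- multiply $\pi$ and $\alpha_{12}$ by $g(u\mid x,y)$;
- multiply $\nu_1$ and $\alpha_{13}$ by $g_1(u\mid x)$;
- multiply $\nu_2$ and $\alpha_{23}$ by $g_2(u\mid y)$.

Renormalize each distribution and leave $\nu_3$ unchanged. Write $\beta[u]$ for the normalizing constant of a reweighted distribution $\beta$. Then (4) holds with
$$Z^u=Z\,\frac{p(u)\,\nu_1[u]\,\nu_2[u]}{\alpha_{12}[u]\,\alpha_{13}[u]\,\alpha_{23}[u]}.$$

Each $\beta[\cdot]$ is a probability distribution, so $\delta(\beta):=D(p\|\beta[\cdot])\ge0$. Put
$$J=I(U;x,y)-I(U;x)-I(U;y),\qquad \Lambda=\sum_{i=1}^2\sum_up(u)\log\frac{\max g_i(u\mid\cdot)}{p(u)}.$$
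On average over $U$:

- $D(\pi\|\nu)$ changes by $J-\delta(\nu_1)-\delta(\nu_2)$;
- $-\log Z$ changes by $\delta(\nu_1)+\delta(\nu_2)-\sum_e\delta(\alpha_e)$;
- $\sum_i\log(n\max\nu_i)$ increases by at most $\Lambda+\delta(\nu_1)+\delta(\nu_2)$.

The conditioned distributions average to $\pi$, so the term $\mathbb E_\pi F$ is unchanged on average. Minimality now gives
$$0\le\mathbb E\,\Phi(\sigma^U)-\Phi(\sigma)\le2J+\lambda\Lambda-\delta(\alpha_{12})-\tfrac12\delta(\nu_1).\tag{6}$$

**Step 2: the pair densities are bounded.** Fix $x_0\in V_1$. Multiply $\nu_1(x_0)$ and $\alpha_{13}(x_0,\cdot)$ by $1-s$, renormalize, and adjust $Z$, keeping $\pi$ fixed. As $s\downarrow0$, the change in $\Phi$ is at most
$$s\big[2\pi_1(x_0)-2\nu_1(x_0)+\nu_1(x_0)+\lambda\nu_1(x_0)\big]+O(s^2).$$
Hence $\pi_1\ge\nu_1/4$. In particular, $\pi_1$ and $\nu_1$ have the same support.

Next fix a pair with $\eta=\pi_{12}(x_0,y_0)>0$. Multiply $\pi(x_0,y_0,\cdot)$ and $\alpha_{12}(x_0,y_0)$ by $1-s$, renormalize, and adjust $Z$. With $K=2\log(\pi/\nu)+F$, the change in $\Phi+\mathbb E_\pi F$ is at most
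$$s\eta\big[\mathbb E_\pi K-\mathbb E_\pi(K\mid x_0,y_0)+1\big]+O(s^2).$$
By (5), $\mathbb E_\pi K\le2M$. Since $F$ and conditional relative entropy are nonnegative,
$$2\log\frac{\pi_{12}(x_0,y_0)}{\nu_1(x_0)\nu_2(y_0)}\le\mathbb E_\pi(K\mid x_0,y_0)\le2M+1.$$
Thus, on the supports of the $\pi_i$,
$$w_{ij}:=\frac{\pi_{ij}}{\pi_i\pi_j}\le16e^{M+1}\le e^{5M}.\tag{7}$$

**Step 3: testing with a rare event.** Let $S\subseteq V_1\times V_2$ have $\eta=\pi_{12}(S)>0$. In (6), let $U=1$ with probability $s1_S(x,y)$, and $U=0$ otherwise. Let $\kappa_i$ be the relative entropy, with respect to $\pi_i$, of the $i$th coordinate conditioned on $S$. Up to errors $O(s^2)$,
$$J=s\eta\Big(\log\frac1\eta-\kappa_1-\kappa_2\Big),\qquad \Lambda\le2s\eta\Big(\log\frac1\eta+1\Big),$$
$$\delta(\alpha_{12})\ge s\eta\Big(\log\frac{\eta}{\alpha_{12}(S)}-1\Big).$$
If $S=A\times V_2$, the last bound also holds for $\delta(\nu_1)$, with $\nu_1(A)$ in place of $\alpha_{12}(S)$.

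We substitute into (6), divide by $s\eta$, and let $s\downarrow0$. For $S=A\times B$ we have $\kappa_1+\kappa_2\ge-\log(\pi_1(A)\pi_2(B))$. Dropping the $\delta$ terms gives $\eta^{1+\lambda}\le e^\lambda\pi_1(A)\pi_2(B)$, and so
$$\pi_{12}(A\times B)\le e^\lambda\big(\pi_1(A)\pi_2(B)\big)^{1-\lambda}.\tag{8}$$

Keeping one $\delta$ term and dropping the $\kappa_i$ gives instead
$$\log\frac{\pi_{12}(S)}{\alpha_{12}(S)}\le3+6\log\frac1{\pi_{12}(S)},\qquad \log\frac{\pi_1(A)}{\nu_1(A)}\le3+6\log\frac1{\pi_1(A)}.$$
Apply these to superlevel sets. Each of the six functions $\log(\pi_e/\alpha_e)$ and $\log(\pi_i/\nu_i)$ then exceeds $\tau$ with $\pi$-probability at most $e^{(3-\tau)/6}$. By Markov's inequality, each is below $-\tau$ with probability at most $e^{-\tau}$. Hence
$$\|\log(\pi_e/\alpha_e)\|_{L^2(\pi)}=O(1),\qquad \|\log(\pi_i/\nu_i)\|_{L^2(\pi)}=O(1).\tag{9}$$

**Step 4: resampling the third coordinate.** Now let $U$ be a conditionally independent copy of $z$ given $(x,y)$, with the kernel defined arbitrarily off the support of $\pi_{12}$. This produces the distributions $\pi^u$ in the statement. By (7), $\Lambda\le10M$. Also
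$$J=\mathbb E_\pi\log\frac{\pi}{\pi^*},\qquad\text{where}\quad \pi^*=\frac{\pi_{12}\pi_{13}\pi_{23}}{\pi_1\pi_2\pi_3}.$$
By (6), it remains to prove $J\le O(\lambda M)$.

The measure $\pi^*$ has the same support as $\pi$. Its pair marginals are $\pi_eY_e$, where for example
$$Y_{12}(x,y)=\mathbb E_{z\sim\pi_3}\,w_{13}(x,z)w_{23}(y,z).$$
By (7) and (8), Lemma 6 applies with $L=5M$. Using (7) again to change measure,
$$\|Y_{12}-1\|_{L^2(\pi_{12})}\le e\,\|Y_{12}-1\|_{L^{5M}(\pi_1\pi_2)}=O(\lambda M).\tag{10}$$
In particular, $\pi^*$ has total mass $Z^*=1+O(\lambda M)$.

Put $\hat\pi=\pi^*/Z^*$. Gibbs' inequality gives $\mathbb E_{\hat\pi}\log(\pi/\pi^*)\le-\log Z^*$, so
$$J\le(\mathbb E_\pi-\mathbb E_{\hat\pi})\log\frac{\pi}{\pi^*}-\log Z^*.$$
By (4), on the common support,
$$\log\frac{\pi}{\pi^*}=-\log Z-\sum_e\log\frac{\pi_e}{\alpha_e}+\sum_i\log\frac{\pi_i}{\nu_i}.$$
The constant term cancels in the difference of expectations. Each other term $f$ depends only on some pair $e$, and contributes $\mathbb E_{\pi_e}[f\,(1-Y_e/Z^*)]$. This is $O(\lambda M)$ by (9), (10) and Cauchy–Schwarz. ∎

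### Proof of Proposition 7

Set $M=5L$ and $\lambda=1/(30C_0t)$, so that $\lambda M\le1/C_0$. We build three lists, one in each $V_i$, until each has length $t$.

Given partial lists and $x\in V$, pad the $i$th list to length $t$ with copies of $x_i$. Let $N(x)$ count the index triples in $[t]^3$ whose entries form a triple outside $E$. Let $R$ be the total number of entries of the unpadded lists that repeat an earlier entry of the same list. Put
$$F=tN+R,\qquad \Psi=\min_\sigma\big(\Phi(\sigma)+\mathbb E_\pi F\big).$$

Initially the lists are empty. Take $\pi$ uniform on $T$, the $\alpha_e$ uniform on the three graphs defining $T$, and the $\nu_i$ uniform. Then $D(\pi\|\nu)\le L$, $Z\ge\mu(T)$ and $\mathbb E_\pi F\le1$. So initially $\Psi\le3L+1\le4L$.

We claim that while $\Psi\le5L$, any incomplete list can be extended so that $\Psi$ increases by at most $L/(3t)$. By symmetry, consider the third list. Take a minimizing state $\sigma$, append a random $u\sim\pi_3$, and use the state $\sigma^u$ from Lemma 8. We bound the three expected changes.

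- The term $\Phi$ increases by at most $C_0\lambda M=L/(6t)$.
- The expectation of $N$ is unchanged. Under the joint law, $(x,y,u)$ and $(x,y,z)$ both have law $\pi$, and each index triple uses only one entry of the third list.
- The term $R$ increases by $\pi_3(B)$, where $B$ is the set of entries already in the third list. By (5), $\nu_3(B)\le te^{5L/\lambda}/n\le n^{-1/2}$ if $c$ is small. The standard inequality $\pi_3(B)\log(1/\nu_3(B))\le D(\pi\|\nu)+\log2$ then gives $\pi_3(B)\le12L/\log n\le L/(6t)$.

Some choice of $u$ therefore proves the claim.

After $3t$ steps, $F$ is constant and $tN+R\le5L<t/2$. Thus $N=0$, and each list has at least $t/2$ distinct entries. ∎

## 6. Proof of Theorem 1

**(a)** We first find an almost homogeneous cylinder intersection. This step is essentially the embedding lemma of [CFS], and we include a short proof.

Let $H$ have vertex set $[h]$, where we may assume $h\ge3$. List all triples of $[h]$ as $e_1,\dots,e_m$. Choose independent uniform vertices $x_1,\dots,x_h$ from disjoint sets of size $\lfloor n/h\rfloor$. Let $p_i$ be the probability that the first $i$ triples have the same edge status as in $H$. Then $p_0=1$ and $p_m=0$.

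Put $\rho=(\log n)^{-4}/2$, and take the first $i$ with $p_i<\rho p_{i-1}$. Then $2\rho p_{i-1}-p_i\ge\rho^m$. Fix the vertices outside $e_i$ so that this inequality holds conditionally.

The event that the first $i-1$ triples agree with $H$ is now a cylinder intersection $T$ in the three remaining variables. Let $E$ be the set of triples whose status differs from that of $e_i$ in $H$. Then
$$2\rho\,\mu(T)-\mu(T\setminus E)\ge\rho^m.$$
So $\mu(T)\ge\rho^m$ and $|T\setminus E|\le(\log n)^{-4}|T|$. Proposition 7 applies with $L=m\log(1/\rho)=O(m\log\log n)$ and $t=\Theta(\log n/L)$. The resulting box in $E$ is a homogeneous tripartite subgraph.

**(b)** Apply (1) with $W=E$ and $\rho=(\log n)^{-4}$. Then apply Proposition 7 with $L=O(d^2\log\log n)$.

**(c)** Choose a prime $q$ between $(\log n)^{1/3}$ and $2(\log n)^{1/3}$. The projective plane of order $q$ has $N=q^2+q+1$ points and $N$ lines. For each pair $a<b$ in $[n]$, choose a point $f(a,b)$ and a line $g(a,b)$, all uniformly and independently. Declare $\{a<b<c\}$ an edge when
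$$f(a,b)\in g(a,c).$$

*The dimension is bounded.* Consider a list of $h$ vertices, allowing repetitions. Its edge pattern is determined by the relative order of the vertices and, for each $a$, the matrix of incidences $f(a,b)\in g(a,c)$.

Each such matrix arises by repeating rows and columns of a matrix with no all-ones $2\times2$ submatrix. The latter has $O(h^{3/2})$ ones by the Kővári–Sós–Turán theorem. So, over all $n$ and $q$, only $2^{O(h^{5/2}\log h)}$ patterns occur.

For large $h$ this is less than $2^{\binom h3}$, so some fixed $H_0$ never occurs. A shattered $d\times d$ box would give $2^{d^3}$ patterns on lists of length $3d$, so $d$ is bounded by an absolute constant.

*There is no large homogeneous subgraph.* Suppose a set $P$ of points and a set $\mathcal L$ of lines span either all possible incidences or none. Then
$$\min(|P|,|\mathcal L|)\le N/\sqrt q.\tag{11}$$
In the first case, one of the sets has at most one element. In the second, the expander mixing lemma gives $|P||\mathcal L|\le N^2/q$, since the incidence graph has degree $q+1$ and second singular value $\sqrt q$.

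Let $t=\lceil30\log n/\log\log n\rceil$. Any three disjoint sets of size $3t$ have subsets of size $t$ that, in some order, satisfy $A<B<C$. To see this, take the first $t$ elements of the set whose $t$th element comes earliest, discard all smaller elements of the other two sets, and repeat.

If $A<B<C$ is homogeneous, then (11) holds for $f(a,B)$ and $g(a,C)$ for every $a\in A$. For a fixed $a$, this has probability at most $2^{N+1}q^{-t/2}\le q^{-t/3}$. These events are independent over $a$. The probability that any such triple of sets is homogeneous is thus at most $n^{3t}q^{-t^2/3}<1$. Since $3t\le100\log n/\log\log n$, this proves (c). ∎

## 7. Regular partitions: proof of Theorem 4

In this section $X$ is a single vertex set, and $x_I$ denotes a subtuple in its inherited order.

**Lemma 9.** *For each $j\ge1$ and elementary $G$ there is an integer $C$ such that the following holds for all integers $L\ge2$ and all sufficiently large $X$. Given colourings $f_i:X^i\to[2^L]$ for $i\le j$, there are colourings $c_i:X^i\to[\ell_i]$ such that:*

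- *$M=\ell_1\cdots\ell_j\le A_j(L^C)$;*
- *$c_i$ is $1/G(2^LM)$-uniform for $2\le i\le j$;*
- *each $f_i(x)$ equals a function of $(c_{|I|}(x_I))_{\emptyset\ne I\subseteq[i]}$ outside a set of measure at most $1/L$.*

*Proof.* For $j=1$, take $c_1=f_1$. Let $j\ge2$, and let $C'$ be the constant for $j-1$. Put $\eta=1/(4L)$ and $\ell_j=2^L/\eta$.

*Choosing a scale.* A colouring $h$ of $X^{j-1}$ defines a partition $\mathcal B_h$ of $X^j$ according to the colours of the $j$ faces. Let $e(K)$ be the minimum of $\mathrm{Ent}(f_j\mid\mathcal B_h)$ over colourings $h$ with at most $2^K$ colours. This function is nonincreasing, with values in $[0,L]$. Define
$$L'(K)=K+5jL,\qquad m(K)=4\,G\big(2^{L'(K)}A_{j-1}(L'(K)^{C'})\big)^2.$$
Iterate $K\mapsto K+jm(K)$, starting from $K=1$. Within $L/\eta^2=16L^3$ steps we reach $K$ with
$$e(K)-e(K+jm)\le\eta^2,\qquad m=m(K).$$
Fix $h$ attaining $e(K)$.

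*Constructing $c_j$.* For each part $b$ of $\mathcal B_h$, choose a map $D_b:[\ell_j]\to[2^L]$ sending the uniform law to within total variation $\eta$ of the law of $f_j$ on $b$.

Let $\mathcal K$ be the set of maps $u$ from $X^j$ to distributions on $[\ell_j]$ with the following property: for uniform $x$ and $a\sim u(x)$, we have $\Pr[D_{b(x)}(a)\ne f_j(x)]\le2\eta$. Here $b(x)$ is the part containing $x$. The set $\mathcal K$ is compact and convex in $L^2(X^j;\mathbb R^{\ell_j})$. Let $u_0$ be the map whose value is always the uniform distribution.

Given $m$ cylinder intersections, refine $h$ to $h'$, with at most $2^{K+jm}$ colours, so that they are unions of parts of $\mathcal B_{h'}$. By the choice of $K$ and Pinsker's inequality, the laws of $f_j$ on a fine part and on its coarse part are, on average, within total variation $\eta$.

On each fine part, couple $x$ with a uniform $a\in[\ell_j]$ so as to maximize the probability that $f_j(x)=D_{b(x)}(a)$. The conditional law of $a$ gives an element $u\in\mathcal K$ such that $u-u_0$ has mean zero on every fine part.

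A *test* is a function $\pm1_T\mathbf e_a$, where $T$ is a cylinder intersection and $\mathbf e_a$ is a coordinate vector. By random sampling, any convex combination $\phi$ of tests is within $m^{-1/2}$ in $L^2$ of an average of $m$ tests. For the $u$ just constructed from these $m$ tests, $u-u_0$ is orthogonal to that average. Since $\|u-u_0\|_2\le1$, we get $\langle u-u_0,\phi\rangle\le m^{-1/2}$.

By the minimax theorem, a single $u\in\mathcal K$ satisfies this inequality for all tests. Draw $c_j(x)\sim u(x)$ independently. There are $2^{O(|X|^{j-1})}$ tests and $|X|^j$ independent choices. By Hoeffding's inequality, for large $X$ some outcome is $2m^{-1/2}$-uniform and satisfies $f_j(x)=D_{b(x)}(c_j(x))$ outside measure $3\eta$.

*The lower levels.* Apply the induction hypothesis, with parameter $L'=L'(K)$, to $f_1,\dots,f_{j-2}$ and $(f_{j-1},h)$. The error for $f_j$ is at most $3\eta+j/L'\le1/L$. Since $2^L\ell_j\le2^{L'}$, all the uniformity requirements hold.

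Each iteration above increases $K+L$ to at most a fixed iterate of $A_{j-1}$ applied to $K+L$. Thus $M$ is at most the $O(L^3)$-fold iterate of $A_{j-1}$ at $L$, which is at most $A_j(L^C)$. ∎

*Proof of Theorem 4.* By Theorem 3(b), the ordered edge set is $\varepsilon/2$-close to a Boolean combination of polynomially many fibres of arity at most $r$. Choose $L=\mathrm{poly}(1/\varepsilon)$ larger than their number and than a large multiple of $1/\varepsilon$. Let $f_i$ record membership in each of the $i$-ary fibres.

Apply Lemma 9 with $j=r$ and the elementary function $x\mapsto(2x)^rG(x)$. Outside a set of measure $\varepsilon/2+2^k/L$, the edge relation is then a function of the colours $c_{|I|}(x_I)$ with $1\le|I|\le r$.

Order $X$ so that the colour classes of $c_1$ are intervals. Cut it into $t=L\ell_1$ consecutive intervals $U_1,\dots,U_t$ of nearly equal size. At most $\ell_1$ of them are not monochromatic. Only $O_k(n^k/L)$ of the $k$-sets meet one of these or have two vertices in one interval, and we make all such sets nonedges. For the remaining $k$-sets, apply the above function to the increasing enumeration. This changes at most $\varepsilon n^k$ sets in total.

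Finally, restrict $c_j$ to each $U_{i_1}\times\dots\times U_{i_j}$ with $i_1<\dots<i_j$. This multiplies the uniformity error by at most $(2t)^r$, which our choice of function absorbs. The product $t\ell_2\cdots\ell_r$ is at most $L\,A_r(L^C)$, which is at most $A_r(\mathrm{poly}(1/\varepsilon))$. ∎
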